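\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Waves with time-analytic trapping perturbations]
{Global estimates for the wave equation with a time-analytic trapping metric or moving obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave equation in dimension $n\geq3$ with a time-dependent metric or a moving obstacle. Nothing is assumed about the rays or the resonances, and the perturbation need not be periodic. If it is analytic and slowly varying in time, we prove that the propagator is bounded on $\dot H^{1/2}\times\dot H^{-1/2}$ uniformly in time, that global Strichartz estimates hold without loss outside a ball, and that the scattering operator exists. Solutions decay locally, in time average at the logarithmic rate found by Burq for static perturbations. Examples show that the energy may nevertheless grow exponentially, and that analyticity in a narrow strip is not sufficient.
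\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq3$ and let $\Ob\subset\{|x|<\rho\}$ be a compact set with smooth boundary, possibly empty, such that $\Omega=\R^n\setminus\Ob$ is connected. We study the mixed problem
\begin{equation}\label{pb}
\left\{\begin{array}{l}
Pu:=\partial_t(m\,\partial_tu+b\cdot\nabla u)+\Div(b\,\partial_tu-a\nabla u)=0\quad\text{in }\R\times\Omega,\\
u=0\quad\text{on }\R\times\partial\Omega,\qquad (u,u^\sharp)(s,\cdot)=(f_1,f_2)=f,
\end{array}\right.
\end{equation}
where $u^\sharp=m\,\partial_tu+b\cdot\nabla u$. The function $m(t,x)$, the vector $b(t,x)$ and the symmetric matrix $a(t,x)$ are real and smooth on $\R\times\overline\Omega$, and they satisfy
\begin{equation}\label{cond}
\begin{array}{l}
(i)\ \ m\geq c_0>0,\quad a\geq c_0I,\quad \|(m,b,a)(t,\cdot)\|_{C^3(\overline\Omega)}\leq C_0\quad\text{for all }t\in\R,\\
(ii)\ (m,b,a)=(1,0,I)\quad\text{for }|x|\geq\rho.
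\end{array}
\end{equation}
For $\Ob=\varnothing$, $m=1$ and $b=0$ this is the equation $\partial_t^2u-\Div(a\nabla u)=0$ treated by Kian \cite{Ki1}. The wave equation outside a slowly moving obstacle takes the form \eqref{pb} after a change of variables (see Section 7).

Let $\Delta_D$ be the Dirichlet Laplacian in $\Omega$. For $|\gamma|\leq1$ denote by $\dot H_D^\gamma$ and $H^\gamma_D$ the spaces with norms $\|(-\Delta_D)^{\gamma/2}\cdot\|_{L^2}$ and $\|(1-\Delta_D)^{\gamma/2}\cdot\|_{L^2}$. Put
\[
\dot\Hh_\gamma=\dot H_D^\gamma\times\dot H_D^{\gamma-1}\quad(0\leq\gamma\leq1),\qquad \Hh=\dot\Hh_{1/2}.
\]
The propagator of \eqref{pb} is $\U(t,s)f=(u,u^\sharp)(t)$. We write $U_0(t)$ for the free group on $\Hh_0=\dot H^{1/2}(\R^n)\times\dot H^{-1/2}(\R^n)$.

In \cite{Ki1} global Strichartz estimates are proved for a $T$-periodic metric, in odd dimension, under two hypotheses. The first one, (H1), says that no ray is trapped. The second one, (H2), says that the Lax--Phillips operator $Z(T,0)$ has no spectrum in $\{|z|\geq1\}$. Our aim is to find what remains true with arbitrary trapping. We drop (H1), (H2) and the periodicity, and we impose a condition which concerns only the dependence on $t$.

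\medskip
\noindent$(\mathrm A)_{r,\eps}$\quad The map $t\mapsto(m,b,a)(t,\cdot)\in C^3(\overline\Omega)$ extends holomorphically to the strip $|\im t|<r$, and $\|\partial_t(m,b,a)(t,\cdot)\|_{C^3}\leq\eps$ in this strip.
\medskip

\begin{Thm}\label{main}
There exist $r,\eps,R>0$, depending only on $n,\Ob,\rho,c_0,C_0$, with the following property. Assume \eqref{cond} and $(\mathrm A)_{r,\eps}$. Let $\chi\in C_0^\infty(\R^n)$, $\psi\in C_0^\infty(|x|>R)$ and
\[
\frac{2(n+1)}{n-1}\leq p\leq\infty,\qquad\frac1p+\frac nq=\frac{n-1}2.
\]
Then for all $s\in\R$ and $f\in\Hh$ the solution of \eqref{pb} satisfies
\begin{gather}
\sup_{t\in\R}\|\U(t,s)f\|_\Hh\leq C\|f\|_\Hh,\label{bd}\\
\|u\|_{L^p(\R,L^q(|x|>R))}+\|\psi u\|_{L^2(\R,H^{1/2})}\leq C\|f\|_\Hh,\label{str}
\end{gather}
and, for every interval $I$ of length $|I|\geq2$,
\begin{equation}\label{dec}
\frac1{|I|}\int_I\|\chi u(t)\|^2_{L^2(\Omega)}\,dt\leq\frac C{\log|I|}\|f\|^2_\Hh.
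\end{equation}
Moreover, $\|\chi u(t)\|_{L^2}\to0$ as $t\to\pm\infty$. The constants depend only on $n,\Ob,\rho,c_0,C_0$ and on $p,\chi,\psi$.
\end{Thm}

\begin{cor}\label{scat}
Under the assumptions of Theorem \ref{main}, let $\chi=1$ for $|x|\leq R+1$. For every $f_-\in\Hh_0$ there are unique $f\in\Hh$ and $f_+\in\Hh_0$ such that
\begin{align*}
&\lim_{t\to-\infty}\|\U(t,0)f-(1-\chi)U_0(t)f_-\|_\Hh=0,\\
&\lim_{t\to+\infty}\|(1-\chi)\U(t,0)f-U_0(t)f_+\|_{\Hh_0}=0.
\end{align*}
The scattering operator $f_-\mapsto f_+$ is bounded on $\Hh_0$.
\end{cor}

\begin{cor}\label{res}
Assume in addition that $n$ is odd, $\Ob=\varnothing$, $m=1$, $b=0$ and that $a$ is $T$-periodic. Then $Z(T,0)$ has no eigenvalue $z$ with $|z|\geq1$, whether or not the metric is trapping.
\end{cor}

The next result shows that the exponent $1/2$ and the width of the strip are both essential.

\begin{Thm}\label{opt}
Let $\Ob=\varnothing$, $m=1$ and $b=0$. There exist $\rho,c_0,C_0,r_1>0$ such that the following holds in the class of scalar metrics $a(t,x)$ satisfying \eqref{cond}.

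(i) For all $r,\eps>0$ there are $\delta,c>0$ and a time-periodic metric satisfying $(\mathrm A)_{r,\eps}$ such that
\[
\|\U(t,0)\|_{\mathcal L(\dot\Hh_\gamma)}\geq c\,e^{\delta|\gamma-1/2|t},\qquad t\geq0,\quad0\leq\gamma\leq1.
\]

(ii) For every $\eps>0$ there is a metric satisfying $(\mathrm A)_{r_1,\eps}$ such that $\sup_{t\geq0}\|\U(t,0)\|_{\mathcal L(\Hh)}=\infty$.
\end{Thm}

\begin{rem}
For given $r,\eps$ and small $\delta$, condition $(\mathrm A)_{r,\eps}$ holds for $a(\delta t,x)$ whenever $t\mapsto a(t,\cdot)\in C^3$ is bounded and holomorphic in some strip. The total change of the metric may be large, and trapped rays may appear and disappear. The condition also holds for $a_0(x)+\delta a_1(x)\cos\omega t$, with any fixed $\omega$. On the other hand, let $\kappa>1$ and $\delta>0$. By the Cauchy inequalities, the metric of Theorem \ref{opt} (ii) satisfies $\|\partial_t^ka\|_{C^3}\leq\delta^k(k!)^\kappa$ for all $k\geq1$, if $\eps$ is small. So slow variation in a Gevrey class does not imply \eqref{bd}.
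\end{rem}

\begin{rem}\label{sharp}
Already for static metrics the rate in \eqref{dec} is optimal, and for $p<\infty$ the restriction to $|x|>R$ in \eqref{str} cannot be removed (see Section 7). We do not assert that $\chi\U(t,0)f\to0$ in $\Hh$. A part of the wave might stay in a ball while its frequency tends to infinity.
\end{rem}

Global bounds for time-dependent perturbations have so far required control of the rays. Cooper and Strauss \cite{CS} treated star-shaped moving bodies, and Kian \cite{Ki1,Ki2} non-trapping periodic perturbations under a condition on the resonances. Metcalfe and Tataru \cite{MT} treated small perturbations of the flat metric, and Metcalfe, Sterbenz and Tataru \cite{MST} slowly varying non-trapping ones. See \cite{AT} for damped waves. With trapping, the energy can grow exponentially, as shown by Popov and Rangelov \cite{PR} and by Colombini and Rauch \cite{CR}; see also \cite{CK} for one space dimension and \cite{CPR} for potentials. Theorem \ref{opt} (i) rests on the mechanism of \cite{PR,CR}. Petkov and Georgiev \cite{PG} obtained local decay for periodic obstacles with boundedness of the energy as a hypothesis.

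For static perturbations arbitrary trapping can be handled. Burq \cite{Bu1} proved logarithmic decay of the local energy, and Moschidis \cite{Mo} extended this to stationary metrics. Cardoso and Vodev \cite{CV} showed that the resolvent has no loss outside a large ball; see \cite{BT} for Strichartz estimates in this region for the Schr\"odinger equation. To our knowledge, Theorem \ref{main} is the first result of this kind for time-dependent perturbations.

Our proof replaces the energy by the wave action, that is, the energy divided by the frequency. This is a classical adiabatic invariant (see \cite{Wh}). We realize it by the multiplier $\tanh(\beta D_t)$. By analyticity, the commutator of this operator with $P$ involves the solution only through $e^{-\beta|D_t|}u$ near the perturbation. Thus a wave of frequency $\tau$ creates action at a rate $O(\eps e^{-2\beta|\tau|})$. Next we show that, for large $\beta$, the same weak norm is controlled by the action carried by the solution, which expresses that the loss by tunnelling is faster than this creation. Here we follow the scheme of \cite{Bu1}, but we need a Carleman estimate with the weight $e^{\varphi(x)D_t}$, which moves $t$ into the complex strip. Weights depending on $D_t$ were introduced by Tataru \cite{Ta} for local unique continuation. The passage to Strichartz estimates follows \cite{SS,Bu2,Ki1}.

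Sections 2 and 3 contain preliminary estimates. The main estimate is proved in Section 4 and Theorem \ref{main} in Section 5. The Carleman estimate is established in Section 6. In Section 7 we discuss moving obstacles and prove Theorem \ref{opt}.

\section{Commutators and local estimates}

In Sections 2--6 we assume, after a dilation, that $\rho=1/2$. We set $\Omega_\varrho=\Omega\cap\{|x|<\varrho\}$ and $D=-i\partial_t$, and we denote by $\hat v(\tau,x)$ the Fourier transform in $t$. The norm and the scalar product of $L^2(\R\times\Omega)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$, and $\|v\|_{(\gamma)}=\|\la D\ra^\gamma v\|$. For $0<\eta\leq1$ we put $P_\eta=e^{-\eta t}Pe^{\eta t}$. Constants may depend on parameters which have already been fixed, but never on $\eta$ or $\eps$. The number $\eps$ is always chosen last.

\subsection{Multipliers in time}
If $c(t)$ is bounded and holomorphic near the strip $|\im t|\leq\beta$, then Cauchy's theorem gives
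\begin{equation}\label{shift}
e^{yD}\,c\,e^{-yD}=c(\cdot-iy),\qquad|y|\leq\beta,
\end{equation}
on functions whose Fourier transform lies in $C_0^\infty(\R)$.

\begin{lem}\label{comm}
Suppose also that $|c'|\leq\eps$ for $|\im t|\leq\beta$. Let $\theta(\tau)=\tanh\beta\tau$, or let $\theta'\in C_0^\infty(\R)$. Then
\[
\|e^{\beta|D|}[\theta(D),c]v\|_{L^2}\leq C\eps\|e^{-\beta|D|}v\|_{L^2},\qquad v\in L^2(\R).
\]
\end{lem}

\begin{proof}
It suffices to bound $\cosh(\beta D)[\theta(D),c]\cosh(\beta D)$ on the functions for which \eqref{shift} holds. If $\theta=\tanh\beta\tau$, this operator equals
\[
\sinh(\beta D)\,c\cosh(\beta D)-\cosh(\beta D)\,c\sinh(\beta D)=\tfrac12\big(c(\cdot-i\beta)-c(\cdot+i\beta)\big),
\]
and its norm is at most $\beta\eps$.

If $\theta'$ is a Schwartz function, so is $t\check\theta(t)$. Schur's test then gives $\|[\theta(D),c(\cdot\pm i\beta)]\|\leq C\eps$. For $\theta'\in C_0^\infty$ this bounds $e^{\pm\beta D}[\theta(D),c]e^{\mp\beta D}$. Moreover, $\theta_1=(\theta-\theta(+\infty))e^{2\beta\tau}$ is a Schwartz function, and
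\[
e^{\beta D}[\theta(D),c]e^{\beta D}=[\theta_1(D),c(\cdot+i\beta)]+\big(c(\cdot+i\beta)-c(\cdot-i\beta)\big)\theta_1(D)
\]
has norm $O(\eps)$. The last term is treated in the same way, with $\theta(-\infty)$.
\end{proof}

Let $\ell(\tau)$ be a positive elliptic symbol, and let $c$ be bounded with $|c^{(j)}|\leq C_j\eps$ for $j\geq1$. The seminorms of the symbol of $[\ell(D),c]\ell(D)^{-1}$ involve only derivatives of $c$, so
\begin{equation}\label{conj}
\|\ell(D)\,c\,\ell(D)^{-1}-c\|_{\mathcal L(L^2)}\leq C_\ell\,\eps.
\end{equation}
We apply Lemma \ref{comm} and \eqref{conj} to the coefficients of $P$, with $x$ as a parameter. Their higher derivatives in $t$ are $O(\eps)$ by the Cauchy inequalities.

\subsection{The mixed problem}
The problem \eqref{pb} is well posed \cite[Section 24.1]{Ho}. The propagator preserves the form
\[
\mathcal B(f,\tilde f)=\int_\Omega(f_2\tilde f_1-f_1\tilde f_2)\,dx.
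\]
This form identifies $\Hh$ with its own dual, and $L^2\times H^{-1}$ with the dual of $H_0^1\times L^2$.

We use freely the following consequences of Hardy's inequality, interpolation and duality. Multiplication by a smooth function which is constant for large $|x|$ is bounded on $\dot H^\gamma_D$. If the function vanishes near $\Ob$, this multiplication is bounded between $\dot H_D^\gamma$ and $\dot H^\gamma(\R^n)$, in both directions. For functions supported in a fixed ball the norms of $\dot H^\gamma_D$ and $H^\gamma_D$ are equivalent. Finally, $C_0^\infty(\Omega)^2$ is dense in $\Hh$.

\begin{lem}\label{loc}
Let $\kappa>0$, $\vartheta\in C_0^\infty(\R)$ and $\vartheta_j=\vartheta(\cdot-j)$. Let $u$ be a smooth solution of $Pu=g$ with the Dirichlet condition and data $f$ at $t=0$, where $f$ and $g$ have compact support. If $\eps$ is small, then
\[
\|\vartheta_ju\|_{(1/2)}+\|\vartheta_j\nabla u\|_{(-1/2)}\leq Ce^{\kappa|j|}\Big(\|f\|_{H_D^{1/2}\times H_D^{-1/2}}+\|g\|_{L^2(\R,H_D^{-1/2})}\Big).
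\]
\end{lem}

\begin{proof}
For $g=0$ the energy $e(t)=\int(m|\partial_tu|^2+a\nabla u\cdot\nabla\bar u+\kappa_1^2|u|^2)\,dx$ satisfies $|e'|\leq C(\eps+\kappa_1)e$. Taking $\kappa_1$ and $\eps$ small, we get $\|\U(t,s)\|\leq Ce^{\kappa|t-s|}$ on $H_0^1\times L^2$, and by duality on $L^2\times H^{-1}$. By Duhamel's formula the map $(f,g)\mapsto\vartheta_ju$ has norm $O(e^{\kappa|j|})$ from $H_D^\gamma\times H_D^{\gamma-1}\times L^2(\R,H_D^{\gamma-1})$ to $H^\gamma(\R,L^2)$ for $\gamma=0,1$. Interpolation gives the bound for $\vartheta_ju$.

Next, $P(\vartheta_ju)=\vartheta_jg+\partial_t(c_1u)+\Div(c_2u)+c_3u$, where the $c_i$ are bounded and vanish for $t\notin\operatorname{supp}\vartheta_j$. Take the scalar product with $\la D\ra^{-1}\vartheta_ju$ and integrate by parts. Let $\mathcal N$ be the right hand side of the claimed estimate. By \eqref{conj} and the first bound,
\[
(c_0-C\eps)\|\vartheta_j\nabla u\|^2_{(-1/2)}\leq C\mathcal N\big(\mathcal N+\|\vartheta_j\nabla u\|_{(-1/2)}\big).
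\]
This proves the lemma.
\end{proof}

We also recall the standard estimates for the free equation.

\begin{prop}\label{free}
Let $(\partial_t^2-\Delta)u=g$ in $\R^{1+n}$ with data $f\in\Hh_0$ at $t=0$, where $g$ vanishes for $x$ outside a fixed ball. For $\chi\in C_0^\infty(\R^n)$ and $p,q$ as in Theorem \ref{main},
\[
\sup_t\|(u,\partial_tu)(t)\|_{\Hh_0}+\|\chi u\|_{L^2(\R,H^{1/2})}+\|u\|_{L^p(\R,L^q)}\leq C\big(\|f\|_{\Hh_0}+\|g\|_{L^2(\R,H^{-1/2})}\big).
\]
Moreover, $U_0(-t)(u,\partial_tu)(t)$ converges in $\Hh_0$ as $t\to\pm\infty$.
\end{prop}

For $g=0$ these are the Strichartz estimates \cite{KT} and the estimate of Smith and Sogge \cite{SS},
\[
\|\chi e^{\pm it\sqrt{-\Delta}}h\|_{L^2(\R,H^\gamma)}\leq C\|h\|_{\dot H^\gamma},\qquad 0\leq\gamma\leq(n-1)/2.
\]
The dual of the latter gives the uniform bound and the limits. Together with the Christ--Kiselev lemma \cite{ChK} it gives the $L^pL^q$ bound, as $p>2$. The local $L^2$ bound for the source term follows from Plancherel's theorem, since $\chi(z^2-\Delta)^{-1}\chi:H^{-1/2}\to H^{1/2}$ is bounded uniformly in $\re z>0$ for $n\geq3$.

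\section{Outgoing solutions of the free equation}

The following lemma is a version, for complex frequencies, of the estimates for Hankel functions in \cite{Bu1}.

\begin{lem}\label{ext}
Let $z=\eta+i\tau$ with $0<\eta\leq1$, and let $w\in H^2(|x|>1)$ satisfy $\Delta w=z^2w$. Put
\[
M(\varrho)=\int_{|x|=\varrho}|w|^2\,dS,\qquad J=\eta\int_{|x|>1}|w|^2\,dx.
\]
Then $M$ is non-increasing on $[1,\infty)$. If $\tau\neq0$, $L\geq3|\tau|$ and $\varrho\geq2$, then
\begin{equation}\label{rel}
M(\varrho)\leq2e^{-L/2}M(1)+4\Theta J,\qquad\Theta=\exp\big(4L(L+1)/|\tau|\big).
\end{equation}
If in addition $\varrho\geq2L/|\tau|$, then \eqref{rel} holds with $\Theta=1$.
\end{lem}

\begin{proof}
By orthogonality we may assume that $w$ is the product of $\varrho^{(1-n)/2}y(\varrho)$ and a normalized spherical harmonic of degree $l$, so that $M=|y|^2$. With $\mu=l+(n-2)/2$ and $\nu=(\mu^2-1/4)^{1/2}\geq0$ we have
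\[
y''=(\nu^2\varrho^{-2}+z^2)y,
\]
and $y$ is a multiple of $\varrho^{1/2}K_\mu(z\varrho)$. A computation gives
\[
\Big(|y'+zy|^2-\frac{\nu^2}{\varrho^2}|y|^2\Big)'=2\eta\Big(|y'+zy|^2+\frac{\nu^2}{\varrho^2}|y|^2\Big)+\frac{2\nu^2}{\varrho^3}|y|^2\geq0.
\]
Since $y$ and $y'$ vanish at infinity, we obtain
\begin{equation}\label{ric}
|y'+zy|\leq\nu|y|/\varrho.
\end{equation}
Hence, for fixed $\varrho$, the function $z\mapsto y'/y+z$ is bounded and holomorphic in $\re z>0$. At $z=i\tau\neq0$ its real part has the boundary value $\frac12\partial_\varrho\log\big(\varrho|H_\mu^{(1)}(|\tau|\varrho)|^2\big)$. This is non-positive for $\mu\geq1/2$, by Nicholson's formula \cite[\S13.74]{Wa}. The maximum principle gives $\re(y'/y)\leq-\eta$, so $M$ is non-increasing.

Suppose that $\nu>L$. On $[1,2]$ we have
\begin{equation}\label{convex}
M''\geq2(\nu^2/4-\tau^2)M\geq\nu^2M/4.
\end{equation}
Since $M'(2)\leq0$, it follows that $M(1)\geq M(2)\cosh(\nu/2)$. Thus $M(\varrho)\leq2e^{-L/2}M(1)$.

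Suppose that $\nu\leq L$. The equation gives $\im(y'\bar y)(\varrho)=-2\eta\tau\int_\varrho^\infty M$. For $\varrho\geq2L/|\tau|$, \eqref{ric} gives $|\im(y'\bar y)+\tau M|\leq|\tau|M/2$, and therefore $M(\varrho)\leq4J$. For smaller $\varrho$ we integrate the inequality $|M'|\leq2(1+L)M$, which also follows from \eqref{ric}.
\end{proof}

\section{$L^2$ integrability of the regularized local energy}

In this section we use the following estimate, whose proof is postponed to Section 6.

\begin{Thm}\label{carl}
There exists $d\geq1$, depending only on $n,\Ob,c_0,C_0$, such that the following holds for every $\beta\geq d$. If $(\mathrm A)_{\beta+2,\eps}$ is satisfied with $\eps$ small enough, depending on $\beta$, then
\[
\|e^{-\beta|D|}V\|_{H^2(\R\times\Omega)}\leq C\|e^{-(\beta-d)|D|}P_\eta V\|
\]
for all $0<\eta\leq1$ and all $V\in H^2(\R\times\Omega)$ which vanish on $\R\times\partial\Omega$ and for $|x|\geq4$.
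\end{Thm}

We fix
\[
L_1=4(d+1),\qquad\beta=d+1+2L_1^2,\qquad r=2(\beta+2),\qquad R_0=8(\beta+1)+2,
\]
and a smooth function $\zeta(t)$ equal to $0$ for $t\leq-1/4$ and to $1$ for $t\geq0$.

\begin{prop}\label{key}
Assume $(\mathrm A)_{r,\eps}$ with $\eps$ small. Let $f\in\Hh$ be supported in $|x|<R_0+1$. Let $g$ be supported in $t\geq0$ and, with respect to $x$, in a compact subset of $\{R_0<|x|<R_0+1\}$. Let $u$ solve $Pu=g$ with the Dirichlet condition and data $f$ at $t=0$. Put
\[
v=e^{-\eta t}\zeta u,\qquad N=\|f\|_\Hh+\|g\|_{L^2(\R,H^{-1/2})}.
\]
Then for $\chi\in C_0^\infty(\R^n)$, $\psi\in C_0^\infty(|x|>R_0-1)$ and $0<\eta\leq1$,
\begin{equation}\label{keyest}
\|e^{-\beta|D|}\chi v\|+\|\psi v\|_{L^2(\R,H^{1/2})}+\A\leq CN,
\end{equation}
where
\[
\A^2=\eta\,\|(\partial_t+\eta)v\|^2_{(-1/2)}+\eta\,\|\nabla v\|^2_{(-1/2)}.
\]
\end{prop}

The quantity $\A^2$ is the wave action, averaged over a time $1/\eta$. The rest of this section is devoted to the proof of Proposition \ref{key}.

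\subsection{Reductions}
For fixed $\eta$, a bound on $\A$ bounds $v$ in $L^2$. Hence \eqref{keyest} passes to limits in the sense of distributions. We may therefore assume that $f\in C_0^\infty(\Omega)^2$ and $g\in C_0^\infty(\{t>0\})$.

For the same reason we may replace each coefficient $c(t,x)$ by $c(j\tanh(t/j),x)$ and let $j\to\infty$ at the end. For large $j$ the new coefficients satisfy \eqref{cond} and $(\mathrm A)_{r/2,2\eps}$, and their time derivatives decay exponentially. The energy estimates for $u$ and $\partial_tu$, together with elliptic regularity, show that the derivatives of $u$ of order at most $2$ grow at most polynomially in $L^2(\Omega)$. Thus we may assume that $v\in H^2(\R\times\Omega)$, and all the norms below are finite.

We have $P_\eta v=F+e^{-\eta t}g$ with $F=e^{-\eta t}[P,\zeta]u$. The function $F$ is supported in $-1/4\leq t\leq0$, and Lemma \ref{loc} gives
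\begin{equation}\label{F}
\|F\|_{(-1/2)}\leq CN.
\end{equation}
Choose $\chi_0\in C_0^\infty(|x|<4)$ equal to $1$ for $|x|\leq3$, and set
\[
X=\|e^{-\beta|D|}\chi_0v\|_{H^2(\R\times\Omega)}.
\]

Choose $\chi_1\in C_0^\infty(|x|<3/4)$ equal to $1$ near $\{|x|\leq1/2\}$. Let $u_0$ solve $(\partial_t^2-\Delta)u_0=g$ in $\R^{1+n}$ with data $(1-\chi_1)f$, and put
\[
v_0=(1-\chi_1)e^{-\eta t}\zeta u_0,\qquad v_1=v-v_0,\qquad z=\eta+i\tau.
\]
Then, for every $\chi\in C_0^\infty(\R^n)$,
\begin{equation}\label{v0}
\|\chi v_0\|^2_{L^2(\R,H^{1/2})}+\|\la D\ra^{-1}v_0\|^2_{L^2(\R,H^1(\Omega_2))}+\eta\int|z|\,\|\hat v_0(\tau)\|_{L^2}^2\,d\tau\leq CN^2.
\end{equation}
The first bound is contained in Proposition \ref{free}. The second follows from that proposition and the interior estimate for $z^2-\Delta$ in $|x|<3$. For the third we use $|z|\leq|\xi|+|z|^2/|\xi|$, which bounds this term by
\[
C\eta\int e^{-2\eta t}\|(\zeta u_0,\partial_t(\zeta u_0))(t)\|_{\Hh_0}^2\,dt\leq CN^2.
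\]
Here we used that $\zeta'u_0$ is supported in a fixed ball.

By finite speed of propagation, $u=u_0$ for $|x|>3/4+|t|$. Therefore
\[
P_\eta v_1=G:=F-(1-\chi_1)e^{-\eta t}[\partial_t^2,\zeta]u_0-e^{-\eta t}\zeta[\Delta,\chi_1]u_0
\]
vanishes for $|x|>1$, and Lemma \ref{ext} applies to $\hat v_1(\tau)$. Denote the corresponding quantities by $M_\tau(\varrho)$ and $J_\tau$. The trace theorem and \eqref{v0} give, for every fixed $\tau_0>0$,
\begin{gather}
\int e^{-2\beta|\tau|}M_\tau(1)\,d\tau\leq C(X^2+N^2),\label{M1}\\
\int_{|\tau|\geq\tau_0}\la\tau\ra J_\tau\,d\tau\leq C(\A^2+N^2).\label{J}
\end{gather}

\subsection{Local norms are controlled by the action}

\begin{lem}\label{low}
There exists $\tau_0>0$ such that
\[
\int_{|\tau|\leq\tau_0}M_\tau(1)\,d\tau\leq C(N^2+\eps^2X^2).
\]
\end{lem}

\begin{proof}
Let $\theta\in C_0^\infty(-2\tau_0,2\tau_0)$ be equal to $1$ on $[-\tau_0,\tau_0]$, where $\tau_0\leq1$. Put $V=\theta(D)v_1$, so that
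\[
P_\eta V=\theta(D)G+[P_\eta,\theta(D)]v_1.
\]
The commutator is supported in $|x|\leq1/2$, where $v_1=v$. By Lemma \ref{comm} its $L^2$ norm is at most $C\eps X$. Let $\|V\|_*$ denote the norm of $L^2(\R,H^1(\Omega_1))$. By \eqref{F} and Proposition \ref{free}, we have $|\la\theta(D)G,V\ra|\leq CN\|V\|_*$.

Multiply the equation by $\bar V$, integrate over $\R\times\Omega_1$ and take the real part. This gives
\begin{multline*}
\int_{\R\times\Omega_1}\Big(a\nabla V\cdot\nabla\bar V+\eta^2m|V|^2-m|\partial_tV|^2-2\re\,(b\cdot\nabla V\,\partial_t\bar V)\Big)\\
-\re\int_{\R\times\{|x|=1\}}\bar V\partial_{|x|}V\leq C(N+\eps X)\|V\|_*.
\end{multline*}
Since $M_\tau'(1)\leq0$, the boundary term on the left is at least $\frac{n-1}2\int_{|x|=1}|V|^2$. Also, $\|\partial_tV\|\leq2\tau_0\|V\|$ on $\R\times\Omega_1$. By Poincar\'e's inequality the left hand side is at least $(c-C\tau_0)\|V\|_*^2$, with $c,C$ independent of $\tau_0$. We take $\tau_0$ small and apply the trace theorem.
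\end{proof}

\begin{lem}\label{tunnel}
For $\chi$ and $\psi$ as in Proposition \ref{key},
\[
X+\|e^{-\beta|D|}\chi v\|+\|\psi v\|_{L^2(\R,H^{1/2})}\leq C(\A+N).
\]
\end{lem}

\begin{proof}
We have $P_\eta(\chi_0v)=\chi_0F-[\Delta,\chi_0]v$. In the shell $\Sigma=\{2<|x|<5\}$ the equation reads $(z^2-\Delta)\hat v=\hat F$, so
\[
\|[\Delta,\chi_0]\hat v(\tau)\|_{L^2}\leq C\la\tau\ra\|\hat v(\tau)\|_{L^2(\Sigma)}+C\|\hat F(\tau)\|_{L^2}.
\]
Theorem \ref{carl}, \eqref{F}, \eqref{v0} and the monotonicity of $M_\tau$ yield
\[
X^2\leq CN^2+C\int e^{-2(\beta-d-1)|\tau|}M_\tau(2)\,d\tau.
\]
For $|\tau|\leq\tau_0$ we use Lemma \ref{low}. For $|\tau|\geq\tau_0$ we use \eqref{rel} with $L=L_1|\tau|+L_2$, where $L_2>0$ is to be chosen. We have
\[
e^{-L/2}=e^{-L_2/2}e^{-2(d+1)|\tau|},\qquad\Theta\leq C(L_2)e^{4L_1^2|\tau|}=C(L_2)e^{2(\beta-d-1)|\tau|}.
\]
Hence \eqref{M1} and \eqref{J} give
\[
X^2\leq C(\eps^2+e^{-L_2/2})X^2+C(L_2)(\A^2+N^2),
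\]
where $C$ does not depend on $L_2$. Taking $L_2$ large and $\eps$ small, we obtain $X\leq C(\A+N)$. The bound for $e^{-\beta|D|}\chi v$ now follows from \eqref{v0}, \eqref{M1} and the monotonicity of $M_\tau$.

Finally, the interior estimate for $z^2-\Delta$ and interpolation give
\[
\|\psi\hat v_1(\tau)\|^2_{H^{1/2}}\leq C\la\tau\ra M_\tau(R_0-2).
\]
For $|\tau|\geq\tau_0$ apply Lemma \ref{ext} with $L=4(\beta+1)|\tau|$. Since $R_0-2=2L/|\tau|$, we may take $\Theta=1$. Thus
\[
\la\tau\ra M_\tau(R_0-2)\leq Ce^{-2\beta|\tau|}M_\tau(1)+4\la\tau\ra J_\tau.
\]
For $|\tau|\leq\tau_0$ the same inequality holds without the last term, by monotonicity. We conclude by \eqref{v0}, \eqref{M1} and \eqref{J}.
\end{proof}

\subsection{Balance of the action}

\begin{lem}\label{action}
Let $\psi=1$ near $\{R_0\leq|x|\leq R_0+1\}$. Then
\[
\A^2\leq C\eps X^2+CN^2+CN\|\psi v\|_{L^2(\R,H^{1/2})}.
\]
\end{lem}

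\begin{proof}
Put $h=\tanh(\beta D)$ and $k=D^{-1}\tanh(\beta D)$. The symbol of $k$ is positive and elliptic of order $-1$, and $k(\partial_t+\eta)=\eta k+ih$. Write $\mathsf p=(\partial_t+\eta)v$ and $\mathsf q=\nabla v$. Since $\mathsf p=0$ on the boundary, an integration by parts gives
\begin{align*}
\re\la P_\eta v,k\mathsf p\ra
={}&\re\la(\eta k+ih)(m\mathsf p+b\cdot\mathsf q),\mathsf p\ra+\re\la(\eta k-ih)(a\mathsf q-b\mathsf p),\mathsf q\ra\\
={}&\eta\re\Big(\la km\mathsf p,\mathsf p\ra+\la ka\mathsf q,\mathsf q\ra+\la[k,b]\cdot\mathsf q,\mathsf p\ra\Big)\\
&+\tfrac12\la i[h,m]\mathsf p,\mathsf p\ra+\re\la i[h,b]\cdot\mathsf q,\mathsf p\ra-\tfrac12\la i[h,a]\mathsf q,\mathsf q\ra.
\end{align*}
By \eqref{conj} with $\ell(D)=k^{\pm1/2}$, the term with the factor $\eta$ is at least
\[
(c_0-C\eps)\,\eta\,\big(\|k^{1/2}\mathsf p\|^2+\|k^{1/2}\mathsf q\|^2\big)\geq c\A^2.
\]
The commutators with $h$ are supported in $|x|\leq1/2$. By Lemma \ref{comm} they contribute $O(\eps X^2)$.

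The left hand side equals $\re\la F+e^{-\eta t}g,(\eta k+ih)v\ra$. The multiplier $\eta k+ih$ is bounded, so the term containing $g$ is at most $CN\|\psi v\|_{L^2(\R,H^{1/2})}$.

For the term containing $F$, write $v=\sum_{j\geq-1}\vartheta_jv$, where $\vartheta\in C_0^\infty(-1,1)$ and $\sum_{j\in\mathbb Z}\vartheta_j=1$. We apply \eqref{F} and Lemma \ref{loc} with $\kappa=1/\beta$. The terms with $j\leq2$ are $O(N^2)$. The symbol of $\eta k+ih$ is bounded and holomorphic in every closed substrip of $|\im\tau|<\pi/(2\beta)$. Hence its convolution kernel is $O(e^{-3|t|/(2\beta)})$ for $|t|\geq1$, together with all its derivatives. The term of index $j\geq3$ is thus $O(e^{-j/(2\beta)}N^2)$, and the sum is $O(N^2)$.
\end{proof}

\noindent\textit{Proof of Proposition \ref{key}.} Lemmas \ref{tunnel} and \ref{action} give
\[
\A^2\leq C\eps(\A+N)^2+CN(\A+N).
\]
For small $\eps$ we get $\A\leq CN$. Lemma \ref{tunnel} then gives \eqref{keyest}.\qed

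\section{Proof of Theorem \ref{main}}

The hypotheses are invariant under translation and reversal of time. By density it suffices to treat $s=0$, $t\geq0$ and $f\in C_0^\infty(\Omega)^2$ with $\|f\|_\Hh=1$. We take $R=R_0+1$.

Let $\chi_2\in C_0^\infty(|x|<R_0+1)$ be equal to $1$ near $\{|x|\leq R_0\}$, and let $u^0$ be the free wave with data $(1-\chi_1)f$. For $t\geq0$ we have
\begin{equation}\label{split}
u=(1-\chi_2)u^0+u^1,
\end{equation}
where $u^1$ has data $\chi_2f$ and $Pu^1=-\mathbf 1_{t>0}[\Delta,\chi_2]u^0$. By Proposition \ref{free}, we can apply Proposition \ref{key} to $v=e^{-\eta t}\zeta u^1$, with $N\leq C$.

\subsection{Strichartz estimates}
Let $\eta\to0$ in \eqref{keyest}. We find $\|\psi u\|_{L^2(\R^+,H^{1/2})}\leq C$ for $\psi\in C_0^\infty(|x|>R_0-1)$. Choose real smooth functions with $\chi_3^2+\chi_4^2=1$, $\chi_4=0$ for $|x|\leq R_0$ and $\chi_4=1$ for $|x|\geq R$. Then $(\partial_t^2-\Delta)(\chi_4u)=-[\Delta,\chi_4]u$ is bounded in $L^2(\R^+,H^{-1/2})$. Proposition \ref{free} gives
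\begin{equation}\label{out}
\sup_{t\geq0}\|\chi_4\U(t,0)f\|_{\Hh_0}+\|\chi_4u\|_{L^p(\R^+,L^q)}\leq C.
\end{equation}
This proves \eqref{str}.

\subsection{Boundedness of the propagator}
Let $T\geq1$ and $\eta=1/T$. We use the first term of \eqref{keyest} for $|\tau|\leq1$ and the last one for $|\tau|\geq1$. For every $\chi\in C_0^\infty(\R^n)$ we get
\begin{equation}\label{ces}
\|\chi v\|^2_{(1/2)}+\|\nabla v\|^2_{(-1/2)}\leq CT.
\end{equation}
Let $\vartheta\in C_0^\infty(0,1)$ be real with $\int\vartheta^2=1$, and put $\vartheta^T(t)=\vartheta(t/T)$. The function $\vartheta^Te^{\eta t}$ is bounded in $C^1$. By Proposition \ref{free}, $\vartheta^T\chi_3(1-\chi_2)u^0$ has norm $O(T^{1/2})$ in $L^2(\R,H^{1/2})\cap H^1(\R,H^{-1/2})$, hence in $H^{1/2}(\R,L^2)$. Therefore \eqref{split} and \eqref{ces} give
\begin{equation}\label{in}
\|\vartheta^T\chi_3u\|_{(1/2)}+\|\vartheta^T\chi_3u^\sharp\|_{(-1/2)}\leq CT^{1/2}.
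\end{equation}

Now let $\tilde u$ be the solution with data $\tilde f\in C_0^\infty(\Omega)^2$ at $t=T$, where $\|\tilde f\|_\Hh=1$. By time reversal, $\tilde u$ satisfies \eqref{in}, and it satisfies \eqref{out} for $t\leq T$. Since $\mathcal B$ is conserved,
\[
T\,\mathcal B(\U(T,0)f,\tilde f)=\int_\R\int_\Omega(\vartheta^T)^2(\chi_3^2+\chi_4^2)(u^\sharp\tilde u-u\tilde u^\sharp)\,dx\,dt.
\]
The part containing $\chi_3$ is $O(T)$ by \eqref{in}, and the part containing $\chi_4$ is $O(T)$ by \eqref{out}. By duality, $\|\U(T,0)f\|_\Hh\leq C$. This proves \eqref{bd} for $|t-s|\geq1$. For $|t-s|<1$ we write $\U(t,s)=\U(t,s+2)\U(s+2,s)$.

\subsection{Local decay}
Let $T\geq2$ and $\eta=1/T$. Separate the frequencies $|\tau|\leq\mu$ and $|\tau|\geq\mu$. By \eqref{keyest}, \eqref{ces} and Proposition \ref{free},
\[
\int_0^T\|\chi u(t)\|^2_{L^2}\,dt\leq C+C\|\chi v\|^2\leq Ce^{2\beta\mu}+CT/\mu.
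\]
The choice $\mu=(\log T)/(4\beta)$ gives \eqref{dec} for $I=[0,T]$. The general case follows from \eqref{bd}.

By \eqref{bd}, the function $w=\chi\zeta u^1$ is bounded in $H^{1/2}_D$ and $\partial_tw$ is bounded in $H^{-1}$. So $w$ is uniformly continuous with values in $L^2$. If $\theta\in C_0^\infty(\R)$ and $\theta(0)=1$, it follows that $\theta(D/\mu)w\to w$ in $L^\infty(\R,L^2)$ as $\mu\to\infty$. Letting $\eta\to0$ in \eqref{keyest}, we see that $\theta(D/\mu)w\in H^1(\R,L^2)$ for each $\mu$. Hence $w(t)\to0$ in $L^2$ as $t\to\infty$. The same is true of $\chi u^0(t)$, which is uniformly continuous and square integrable. This completes the proof of Theorem \ref{main}.\qed

\medskip
\noindent\textit{Proof of Corollary \ref{scat}.} Suppose that the Fourier transform of $f_-$ lies in $C_0^\infty(\R^n\setminus0)^2$, and let $u_-$ be the corresponding free wave. The derivative of $\U(0,t)(1-\chi)U_0(t)f_-$ is $\U(0,t)(0,[\Delta,\chi]u_-(t))$, which decays rapidly by \eqref{bd}. So this expression has a limit $f$ as $t\to-\infty$. By \eqref{bd} the limit exists for all $f_-\in\Hh_0$, depends boundedly on $f_-$, and is the only $f$ with the required property. To obtain $f_+$, apply Proposition \ref{free} to $(1-\chi)u$ and use \eqref{str}.\qed

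\medskip
\noindent\textit{Proof of Corollary \ref{res}.} Recall that $Z(t,s)=P_+\U(t,s)P_-$ acts on $\dot\Hh_1$. Here $P_\pm$ are the projections on the orthogonal complements of the outgoing and incoming spaces of Lax and Phillips for a radius $\rho'>\rho$. The proof of \eqref{dec} for $I=[0,T]$ used only that $\chi_2f\in\Hh$ and that $u^0$ lies in $L^2(\R,H^{1/2}_{\rm loc})$. So it applies to $f\in\dot\Hh_1$ as well.

Suppose that $Z(T,0)f=zf$ with $|z|\geq1$. By \cite[Proposition 1]{Ki1} we have $f=P_-f$ and $Z(t+T,0)f=zZ(t,0)f$ for $t\geq0$. Moreover, $Z(t,0)f=\U(t,0)f$ for $|x|<\rho'$. Thus $u(t+T,x)=zu(t,x)$ for $t\geq0$ and $|x|<\rho'$. By \eqref{dec}, $u$ vanishes on this set, so it is a free wave for $t\geq0$. Then $z^jf=P_+U_0(jT)P_-f$, which is zero for large $j$ by Huygens' principle.\qed

\section{A Carleman estimate with complex translation in time}

In this section we prove Theorem \ref{carl}. We adapt the commutator method of H\"ormander and of Lebeau and Robbiano \cite{LR}. The large parameter is replaced by the operator $D+\sigma$, and the conjugated operator has complex coefficients.

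\subsection{The weight and the conjugated operator}
By \cite[Lemma 1.1]{FI}, on a bounded connected smooth domain there is a smooth function which is positive inside, vanishes on the boundary, and has all its critical points in a prescribed open subset. We apply this to $\Omega_7$. We get a function $\psi_0$ which is positive in $\Omega_7$, vanishes on $\partial\Omega$, and satisfies $\nabla\psi_0\neq0$ on $\overline{\Omega_5}$. Put
\[
d=\max_{\overline{\Omega_5}}e^{\lambda\psi_0},\qquad\varphi=e^{\lambda\psi_0}-\beta,\qquad\text{so that}\quad1-\beta\leq\varphi\leq d-\beta\leq0.
\]
To choose $\lambda\geq1$, consider the symbols
\[
p(t,x,\tau,\xi)=a\xi\cdot\xi-2\tau\,b\cdot\xi-m\tau^2,\qquad p_\varphi=p(t,x,\tau,\xi+is\nabla\varphi)
\]
for $\Xi=(s,\tau,\xi)\neq0$ with $|\tau|\leq s$. Suppose that $p_\varphi=0$. Then $s>0$ and $|\tau|+|\xi|\leq C\kappa$, where $\kappa=s\lambda e^{\lambda\psi_0}$. Moreover, $|\im\partial_\xi p\cdot\nabla\psi_0|\geq c\kappa$ at the point $\xi+is\nabla\varphi$. Hence the Poisson bracket in $(x,\xi)$ satisfies
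\[
\{\re p_\varphi,\im p_\varphi\}=s\,\varphi''(\partial_\xi p,\overline{\partial_\xi p})+\im(\overline{\partial_\xi p}\cdot\partial_xp)\geq(c\lambda-C)\kappa^3.
\]
We fix $\lambda$ so that this is positive. Then $d$ does not depend on $\beta$.

Let $q^0=p_\varphi/(a\nabla\psi_0\cdot\nabla\psi_0)$. The values of the coefficients and of their first derivatives in $x$ range over a compact set. By homogeneity there are $\mu,c>0$ such that
\begin{equation}\label{sub}
\mu|q^0|^2+s\{\re q^0,\im q^0\}\geq c|\Xi|^4\qquad\text{for }|\tau|\leq s.
\end{equation}

Let $\sigma\geq8$ and $S=D+\sigma$. We regard each component of $Z=(S,D,D_{x_1},\dots,D_{x_n})$ as an operator of order one, with symbols $\Xi$, and we put $\|w\|_j=\sum_{|\alpha|=j}\|Z^\alpha w\|$. Until $\sigma$ is fixed, constants which depend on it are written $C_\sigma$.

By \eqref{shift}, the operator $Q=e^{\varphi S}P_\eta e^{-\varphi S}$ is obtained from $P_\eta$ by replacing $D_x$ by $D_x+i(\nabla\varphi)S$ and each coefficient $c(t,x)$ by $c(t-i\varphi(x),x)$. Divide $Q$ by the function $a(t-i\varphi,x)\nabla\psi_0\cdot\nabla\psi_0$, which is bounded away from zero. Let $q=\sum q_{jk}\Xi_j\Xi_k$, with $q_{jk}=q_{kj}$, be the principal symbol of the quotient. The coefficients of $q-q^0$ are $O(\eps)$ in $C^3$, and so are the time derivatives of the $q_{jk}$. Put
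\[
A=\sum Z_j(\re q_{jk})Z_k,\qquad B=\sum Z_j(\im q_{jk})Z_k,\qquad Q_1=A+iB.
\]
Then $\|Q_1w\|\leq C\|Qw\|+C\|w\|_1+C\|w\|$.

\begin{prop}\label{conjest}
For $\sigma$ large and then $\eps$ small, we have $\|S^{-1/2}w\|_2\leq C\|Qw\|$ for all $w\in H^2(\R\times\Omega)$ which vanish on $\R\times\partial\Omega$ and for $|x|\geq4$, and for which $\hat w$ is supported in $\tau\geq-2$.
\end{prop}

\begin{proof}
By density we may assume that $w$ is smooth with all derivatives in $L^2$. Put $W=S^{-1/2}w$. On the support of $\hat w$ we have $\tau+\sigma\geq\max(|\tau|,\sigma/2)$. Hence
\begin{equation}\label{lower}
\|w\|\leq C\sigma^{-1}\|w\|_1,\qquad\|W\|_1\leq C\sigma^{-1}\|W\|_2,\qquad\|w\|_1\leq C\sigma^{-1/2}\|W\|_2.
\end{equation}
Near $\partial\Omega$ we use local coordinates $(x',x_n)$ with $x_n=\psi_0$. The coefficient of $D_{x_n}^2$ is then $1$ in $A$ and $0$ in $B$. Let $y=\partial_{x_n}w|_{\R\times\partial\Omega}$, let $|\cdot|_0$ be the norm of $L^2(\R\times\partial\Omega)$, and put
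\[
|y|^2_{1/2}=\|y\|^2_{L^2(\R,H^{1/2}(\partial\Omega))}+|S^{1/2}y|_0^2.
\]
If $\Ob=\varnothing$, all the terms containing $y$ are absent.

\smallskip
\noindent\textit{Step 1: integration by parts.} Since $w=0$ on the boundary,
\[
\|Q_1w\|^2=\|Aw\|^2+\|Bw\|^2+\re\la i[A,B]w,w\ra+\re\int_{\R\times\partial\Omega}iBw\,\bar y\,\frac{dt\,dS_x}{|\nabla\psi_0|}.
\]
On the boundary the coefficient of $\xi_n$ in $\im q^0$ is $2\lambda s$. So $iBw=(2\lambda S+B'+O(1))y$ there, where $B'$ is a combination of $S,D,D_{x'}$ whose coefficients are $O(\eps)$ in $C^1$. The boundary term is therefore at least
\begin{equation}\label{bterm}
c|S^{1/2}y|_0^2-C(\eps+\sigma^{-1})|y|^2_{1/2}.
\end{equation}

\smallskip
\noindent\textit{Step 2: the interior terms.} Let $\Lambda=\ell(D)$, where $\ell\geq\sigma/2$ is an elliptic symbol of order one equal to $\tau+\sigma$ for $\tau\geq-2$. Then $w=\Lambda^{1/2}W=\Lambda^{-1/2}SW$. If $\sigma\geq2\mu$, \eqref{conj} gives
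\[
\|Aw\|^2\geq\mu\|\Lambda^{-1/2}A\Lambda^{1/2}W\|^2\geq\mu\|AW\|^2-C_\sigma\eps\|W\|_2^2,
\]
and the same holds for $B$. Up to an operator of order two with bounded coefficients, $i[A,B]=\sum Z_jc_{jkl}Z_kZ_l$ with real $c_{jkl}$, and
\[
\sum c_{jkl}\Xi_j\Xi_k\Xi_l=\{\re q^0,\im q^0\}+O(\eps|\Xi|^3).
\]
We integrate by parts once, which produces no boundary term, and we use \eqref{conj} and \eqref{lower}. It follows that the sum of the three interior terms is at least $\mathcal G(W)-(C\sigma^{-1}+C_\sigma\eps)\|W\|_2^2$, where
\[
\mathcal G(W)=\mu\|AW\|^2+\mu\|BW\|^2+\re\sum\la c_{jkl}Z_kZ_lW,Z_jSW\ra.
\]
By \eqref{sub}, the principal symbol of this form is at least $c|\Xi|^4$ for $|\tau|\leq s$.

We claim that $\mathcal G(W_0)\geq c\|W_0\|_2^2$ if $W_0\in H_0^2(\R\times\Omega_5)$ has time frequencies in $\tau\geq-2$. Take a fine partition $\sum\phi_j(x)^2=1$ on $\overline{\Omega_5}$, and a real Schwartz function $\vartheta$ with $\int\vartheta^2=1$ and $\operatorname{supp}\hat\vartheta\subset[-1,1]$. Then
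\[
\mathcal G(W_0)=\sum_j\int\mathcal G\big(\phi_j\vartheta(\cdot-t_0)W_0\big)\,dt_0+O(\sigma^{-1})\|W_0\|_2^2.
\]
In each term freeze the coefficients at $t_0$ and at a point of $\operatorname{supp}\phi_j\cap\overline{\Omega_5}$. The total error is a small multiple of $\|W_0\|_2^2$, since the partition is fine and the time derivatives of the coefficients are $O(\eps)$. The localized functions have time frequencies in $\tau\geq-3$, where $|\tau|\leq\tau+\sigma$. Extending them by zero and applying Plancherel's theorem, we obtain the claim.

Next, lift the normal derivative $S^{-1/2}y$ of $W$. In local coordinates we use the multiplier $x_n\exp(-x_n(|D_{x'}|^2+S^2)^{1/2})$, followed by a cut-off in $x$. This gives $W=W_0+W_1$, with $W_0$ as in the claim and $\|W_1\|_2\leq C\sigma^{-1/2}|y|_{1/2}$. Together with \eqref{bterm}, we get
\begin{equation}\label{almost}
\|W\|_2^2+|S^{1/2}y|_0^2\leq C\|Q_1w\|^2+C(\eps+\sigma^{-1})|y|^2_{1/2}.
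\end{equation}

\smallskip
\noindent\textit{Step 3: the normal derivative.} We show that
\begin{equation}\label{trace}
|y|_{1/2}\leq C\big(\|Q_1w\|+|S^{1/2}y|_0+\|w\|_1\big).
\end{equation}
A partition of unity in $x$ produces errors $O(\|w\|_1)$. So we may work in a half-space, with coefficients extended from a small coordinate patch. Let $\Pi=\theta(|D_{x'}|/(M\la S\ra))$, where $M$ is large and $\theta$ is smooth, $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$.

Every second order term of $Q_1$ other than $D_{x_n}^2$ contains one of $S$, $D$, $D_{x'}$, and $DS^{-1}$ is bounded on $\tau\geq-2$. The commutator estimate for Lipschitz functions \cite[Section 3.6]{Tay} gives $\|[Q_1,\Pi]w\|\leq C_M\|w\|_1$. The constant is independent of $\sigma$, as one sees by conjugating with $e^{i\sigma t}$.

For fixed $t$, the part of $Q_1$ of second order in $D_x$ is a small perturbation of a real elliptic operator. The $H^2$ estimate for the Dirichlet problem gives
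\[
\|D_x^2\Pi w\|\leq C\big(\|Q_1w\|+\|SD_x\Pi w\|+\|S^2\Pi w\|\big)+C_M\|w\|_1.
\]
The two terms containing $S$ are at most $CM^{-1}\|D_x^2\Pi w\|$, and we fix $M$ so large that they are absorbed. The trace theorem then bounds $|\Pi y|_{1/2}$ by $C(\|Q_1w\|+\|w\|_1)$. Since $|(1-\Pi)y|_{1/2}\leq C|S^{1/2}y|_0$, this proves \eqref{trace}.

Insert \eqref{trace} in \eqref{almost} and use \eqref{lower}. For $\sigma$ large and $\eps$ small all the error terms are absorbed, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{carl}}
We now fix $\sigma$. Let $\theta$ be smooth, equal to $0$ for $\tau\leq-2$ and to $1$ for $\tau\geq-1$. Since $\varphi\leq0$, Proposition \ref{conjest} applies to $w=e^{\varphi S}\theta(D)V$. We have
\[
Qw=e^{\varphi S}\theta(D)P_\eta V+e^{\varphi S}[P_\eta,\theta(D)]V.
\]
As $\varphi\leq d-\beta$, the first term has norm at most $C\|e^{-(\beta-d)|D|}P_\eta V\|$. As $|\varphi|\leq\beta$, Lemma \ref{comm} bounds the second by $C\eps\|e^{-\beta|D|}V\|_{H^2}$. Finally, $-\varphi\leq\beta-1$, so that $e^{-\beta|\tau|}e^{-\varphi(\tau+\sigma)}\leq Ce^{-|\tau|}$ for $\tau\geq-2$. Hence
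\[
\|e^{-\beta|D|}\theta(D)V\|_{H^2}\leq C\|S^{-1/2}w\|_2\leq C\|e^{-(\beta-d)|D|}P_\eta V\|+C\eps\|e^{-\beta|D|}V\|_{H^2}.
\]
The coefficients of $P_\eta$ are real, so the same inequality for $\bar V$ controls the negative frequencies of $V$. We add the two inequalities and take $\eps$ small.\qed

\section{Examples}

\subsection{Moving obstacles}
Let $\Phi(t,\cdot)$ be a smooth family of diffeomorphisms of $\R^n$, equal to the identity for $|x|\geq\rho$. Let $w$ solve the free wave equation outside $\Phi(t,\Ob)$, with the Dirichlet condition. Put $E=D_x\Phi$. A change of variables in the Lagrangian shows that $u(t,x)=w(t,\Phi(t,x))$ solves \eqref{pb} with
\[
m=\det E,\qquad b=-mE^{-1}\partial_t\Phi,\qquad a=mE^{-1}(I-\partial_t\Phi\otimes\partial_t\Phi)(E^{-1})^{\top}.
\]
This gives the following result, in which $\Ob$ has arbitrary smooth shape.

\begin{cor}
For small $\delta>0$, the conclusions of Theorem \ref{main} and Corollary \ref{scat} hold for the obstacle $\Phi(t,\Ob)$ in each of the following cases.

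(i) $\Phi(t,x)=\Phi_1(\delta t,x)$, where $\det D_x\Phi_1\geq c>0$ for real $t$, and the map $t\mapsto\Phi_1(t,\cdot)-\mathrm{id}\in C^4$ is bounded and holomorphic in a strip around the real axis.

(ii) $\Phi(t,x)=x+\delta Y(x)\sin\omega t$, where $Y\in C_0^\infty(\R^n,\R^n)$ and $\omega>0$ are arbitrary.
\end{cor}

\subsection{Exponential growth of the energy}
From now on $\rho=3$. Let $a_0>0$ be a smooth radial function with $a_0=1$ for $|x|\geq1$ and $a_0=|x|^2/25$ for $1/4\leq|x|\leq3/4$. Let $\chi\in C_0^\infty(|x|<3)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ for $|x|\leq2$.

\medskip
\noindent\textit{Proof of Theorem \ref{opt} (i).} Put
\[
\mathbf e(t)=(\cos\tfrac t5,\sin\tfrac t5,0,\dots,0),\qquad\mathbf e^\perp(t)=(-\sin\tfrac t5,\cos\tfrac t5,0,\dots,0),
\]
and define $a$ by $\sqrt{a(t,x)}=\sqrt{a_0(x)}-\delta\chi(x)\,x\cdot\mathbf e^\perp(t)$. For small $\delta$ this periodic metric satisfies $(\mathrm A)_{r,\eps}$, and also the hypothesis of Theorem \ref{main}. One checks directly that
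\[
x_\pm(t)=\pm\tfrac12\mathbf e(t),\qquad\xi_\pm(t)=\pm e^{\pm\delta t}\mathbf e^\perp(t)
\]
are integral curves of the Hamiltonian $\sqrt a\,|\xi|$.

Fix $t>0$. The Gaussian beam construction \cite{Ra2} gives solutions $u_h$ whose Cauchy data at the times $t'\in[0,t]$ are concentrated at the frequency $\xi_\pm(t')/h$. As $h\to0$, the ratio of the $\dot\Hh_\gamma$ norm of these data to their $\Hh$ norm is $(1+o(1))(|\xi_\pm(t')|/h)^{\gamma-1/2}$. By \eqref{bd}, the $\Hh$ norms at the times $0$ and $t$ are comparable, uniformly in $t$. Hence $\|\U(t,0)\|_{\mathcal L(\dot\Hh_\gamma)}\geq c\,e^{\pm\delta(\gamma-1/2)t}$.\qed

\subsection{Instability in a narrow strip}
Let $\mathcal L_0=-\Div(a_0\nabla\cdot)$. We first recall the quasimodes produced by stable trapping (compare \cite{Ra1}). Let $\omega_l^2$ be the first Dirichlet eigenvalue of $\mathcal L_0$ in $|x|<2$ on spherical harmonics of degree $l$. A test function supported in $1/4<|x|<3/4$ shows that $\omega_l\leq l/4$ for large $l$, and clearly $\omega_l\geq cl$.

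On $[1,2]$ the function $M$ associated with the normalized eigenfunction satisfies \eqref{convex}, and $M(2)=0$. So the eigenfunction and its gradient are exponentially small in $L^2(3/2<|x|<7/4)$. Cutting it off in this shell, we find $\kappa>0$ and $e_l\in C_0^\infty(|x|<2)$ such that, for large $l$,
\begin{equation}\label{quasi}
\|e_l\|_{L^2}=1,\qquad\|(\mathcal L_0-\omega_l^2)e_l\|_{L^2}\leq e^{-2\kappa l}.
\end{equation}
For the metric $a_0$, the solution with data $(e_l,0)$ equals $e_l\cos\omega_lt+o(1)$ in $L^2$ for $|t|\leq e^{\kappa l/2}$. Since $\|(e_l,0)\|^2_\Hh\leq Cl$, this proves the two assertions of optimality in Remark \ref{sharp}.

\medskip
\noindent\textit{Proof of Theorem \ref{opt} (ii).} We use an oscillation of the type introduced in \cite{CDS}. Fix $G\geq1$ and put $\omega=\omega_l$, $\delta=e^{-\kappa l}$ and $g(t)=\delta e^{-(\delta t/G)^2}$. Choose $T\in(2\pi/\omega)\mathbb N$ with $G/\delta\leq T\leq2G/\delta$, and define
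\begin{gather*}
y(t)=\cos(\omega t)\exp\int_{-T}^tg(s)\cos^2(\omega s)\,ds,\\
\alpha(t)=\frac{2g}\omega\sin2\omega t-\frac{g'\cos^2\omega t+g^2\cos^4\omega t}{\omega^2}.
\end{gather*}
Then $y''+\omega^2(1+\alpha)y=0$. Moreover, $(y,y')(T)=\Gamma\,(y,y')(-T)$, where $\Gamma\geq e^{G/2}$ for large $l$. Put $r_1=\kappa/2$. Since $4\omega\leq l$, we have
\[
|\alpha|+|\alpha'|\leq C\delta e^{4\omega r_1}\leq Ce^{-\kappa l/2}\quad\text{for }|\im t|<r_1,\qquad\int_\R|\alpha'|\,dt\leq CG.
\]

Consider the metric $a_0(x)(1+\alpha(t)\chi(x))$. By \eqref{quasi}, the function $y(t)e_l(x)$ solves the corresponding equation up to an error of $L^2$ norm at most $C_Ge^{-2\kappa l}$. The exact solution with the same data at $t=-T$ therefore differs from it at $t=T$ by at most $C_GTe^{-2\kappa l}$ in $\dot\Hh_1$. The difference is supported in $|x|\leq CT$, so its norm in $\Hh$ is at most $C_GT^{3/2}e^{-2\kappa l}$. This tends to zero as $l\to\infty$, while the $\Hh$ norm of the data is bounded below. Thus $\|\U(T,-T)\|_{\mathcal L(\Hh)}>\frac12e^{G/2}$ for large $l$. This inequality is witnessed by fixed smooth data, so it persists under sufficiently small changes of $\alpha$ in $C^1([-T,T])$.

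Apply this construction with $G=j=1,2,\dots$. We obtain functions $\alpha_j$ and times $T_j$, and we can make
\[
\sum_j\ \sup_{|\im t|<r_1}(|\alpha_j|+|\alpha_j'|)
\]
as small as we wish. Each $\alpha_j$ tends to zero at infinity together with its derivative. Hence, if $t_j\to\infty$ fast enough, the metric
\[
a(t,x)=a_0(x)\Big(1+\chi(x)\sum_j\alpha_j(t-t_j)\Big)
\]
satisfies $(\mathrm A)_{r_1,\eps}$ and $\|\U(t_j+T_j,t_j-T_j)\|_{\mathcal L(\Hh)}>\frac12e^{j/2}$ for all $j$. The conservation of $\mathcal B$ gives $\|\U(0,t)\|_{\mathcal L(\Hh)}=\|\U(t,0)\|_{\mathcal L(\Hh)}$. Since $\U(t,s)=\U(t,0)\U(0,s)$, the family $\U(t,0)$, $t\geq0$, is unbounded.\qed

\begin{thebibliography}{99}

\bibitem{AT} N. Arsenault and M. Tohaneanu, \emph{Local energy decay for non-stationary damped wave operators}, arXiv:2606.20879.

\bibitem{BT} J.-M. Bouclet and N. Tzvetkov, \emph{On global Strichartz estimates for non-trapping metrics}, J. Funct. Anal. 254 (2008).

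\bibitem{Bu1} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. 180 (1998).

\bibitem{Bu2} N. Burq, \emph{Global Strichartz estimates for nontrapping geometries: about an article by H. Smith and C. Sogge}, Comm. Partial Differential Equations 28 (2003).

\bibitem{CV} F. Cardoso and G. Vodev, \emph{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds II}, Ann. Henri Poincar\'e 3 (2002).

\bibitem{ChK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{CDS} F. Colombini, E. De Giorgi and S. Spagnolo, \emph{Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps}, Ann. Scuola Norm. Sup. Pisa 6 (1979).

\bibitem{CPR} F. Colombini, V. Petkov and J. Rauch, \emph{Exponential growth for the wave equation with compact time-periodic positive potential}, Comm. Pure Appl. Math. 62 (2009).

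\bibitem{CR} F. Colombini and J. Rauch, \emph{Smooth localized parametric resonance for wave equations}, J. Reine Angew. Math. 616 (2008).

\bibitem{CK} J. Cooper and H. Koch, \emph{The spectrum of a hyperbolic evolution operator}, J. Funct. Anal. 133 (1995).

\bibitem{CS} J. Cooper and W. Strauss, \emph{Energy boundedness and decay of waves reflecting off a moving obstacle}, Indiana Univ. Math. J. 25 (1976).

\bibitem{FI} A. Fursikov and O. Imanuvilov, \emph{Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{Ki1} Y. Kian, \emph{Global Strichartz estimates for the wave equation with a time-periodic non-trapping metric}, arXiv:1102.4169; Asymptot. Anal. 68 (2010).

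\bibitem{Ki2} Y. Kian, \emph{Local energy decay for the wave equation with a time-periodic non-trapping metric and moving obstacle}, arXiv:1102.4280.

\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).

\bibitem{MST} J. Metcalfe, J. Sterbenz and D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, Amer. J. Math. 142 (2020).

\bibitem{MT} J. Metcalfe and D. Tataru, \emph{Global parametrices and dispersive estimates for variable coefficient wave equations}, Math. Ann. 353 (2012).

\bibitem{Mo} G. Moschidis, \emph{Logarithmic local energy decay for scalar waves on a general class of asymptotically flat spacetimes}, Ann. PDE 2 (2016).

\bibitem{PG} V. Petkov and V. Georgiev, \emph{RAGE theorem for power bounded operators and decay of local energy for moving obstacles}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 51 (1989).

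\bibitem{PR} G. Popov and Ts. Rangelov, \emph{Exponential growth of the local energy for moving obstacles}, Osaka J. Math. 26 (1989).

\bibitem{Ra1} J. Ralston, \emph{Trapped rays in spherically symmetric media and poles of the scattering matrix}, Comm. Pure Appl. Math. 24 (1971).

\bibitem{Ra2} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in Studies in partial differential equations, MAA Stud. Math. 23, 1982.

\bibitem{SS} H. Smith and C. Sogge, \emph{Global Strichartz estimates for nontrapping perturbations of the Laplacian}, Comm. Partial Differential Equations 25 (2000).

\bibitem{Ta} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995).

\bibitem{Tay} M. Taylor, \emph{Pseudodifferential operators and nonlinear PDE}, Birkh\"auser, 1991.

\bibitem{Wa} G. N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

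\bibitem{Wh} G. B. Whitham, \emph{Linear and nonlinear waves}, Wiley, 1974.

\end{thebibliography}

\end{document}
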